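# Cup complexes over quadratic rings: counterexamples to the mod p Lazard conjecture and the Ozsváth–Szabó conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every odd prime $p$ we construct a saturable pro-$p$ group whose mod $p$ cohomology is strictly smaller than that of its Lie algebra. This disproves a conjecture of Garaialde Ocaña, González-Sánchez and Guerrero-Sánchez. The proof takes Mark's cup complex of a surface times a circle and restricts scalars from a quadratic ring in which $p$ is inert. The same computation also disproves the Ozsváth–Szabó conjecture on $HF^\infty$.

## 1. Introduction

### Groups and their Lie rings

When does a group have the same cohomology as its Lie ring? The following results are known.

- Nomizu [N] proved that they agree over $\mathbb R$ for finitely generated torsion-free nilpotent groups. Lambe and Priddy [LP] extended this to all primes outside a finite set depending on the group.
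- Lazard [La] proved that they agree over $\mathbb Q_p$ for saturable pro-$p$ groups, and over $\mathbb F_p$ for uniform groups. Huber, Kings and Naumann [HKN] obtained $\mathbb Z_p$ coefficients for uniform groups.
- Garaialde Ocaña and González-Sánchez [GG] treated low degrees for nilpotent groups of small class.

Garaialde Ocaña, González-Sánchez and Guerrero-Sánchez [GGG] proposed the following, which we call the *mod $p$ Lazard conjecture*.

**Conjecture 1.** If $p$ is odd and $G$ is a saturable pro-$p$ group with $\mathbb Z_p$-Lie algebra $\mathfrak g$, then $H^n(G;\mathbb F_p)\cong H^n(\mathfrak g;\mathbb F_p)$ for all $n$.

Fix a prime $p$ and put $g=2p-1$. Let $O=\mathbb Z[\theta]$, where $\theta$ is a root of a monic integral quadratic that is irreducible mod $p$. Define

$$
L=\left\{\begin{pmatrix}0&z&y\\0&0&x\\0&0&0\end{pmatrix}: z\in O,\ x,y\in O^g\right\},\qquad \Gamma=1+L,
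$$

with diagonal blocks of sizes $1,1,g$. Then $\Gamma$ is torsion-free nilpotent of class two and Hirsch length $8p-2$. Its Lie ring is $L$, regarded as a Lie algebra over $\mathbb Z$.

**Theorem A.**

1. For all $n$ we have $\dim H^n(\Gamma;\mathbb F_p)\le \dim H^n(L;\mathbb F_p)$. The inequality is strict for $n=2p-1,\,2p,\,2p+1$.
2. For odd $p$, the pro-$p$ completion $\Gamma_p$ is saturable with Lie algebra $L\otimes\mathbb Z_p$, and it satisfies the same inequalities. Hence Conjecture 1 is false for every odd prime.
3. For $p\ge5$, Conjecture 1 also fails for the pro-$p$ radical of a parahoric subgroup of $GL_{2p+1}(\mathbb Q_{p^2})$.

In particular, the exceptional primes of Lambe and Priddy cannot be bounded in terms of the nilpotency class.

### Floer homology

Let $Y$ be a closed oriented 3-manifold with triple cup product form $\mu_Y$. Mark's *cup homology* $HC^\infty_*(Y)$ is the homology of $\Lambda^*H^1(Y;\mathbb Z)[U^{\pm1}]$ under $U^{-1}$ times contraction with $\mu_Y$ [M]. Coefficients in $\mathbb F_p$ will mean reduction of this complex mod $p$.

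Mark quotes the following conjecture as motivation but does not address it.

**Conjecture 2** (Ozsváth–Szabó [OS1, Conjecture 4.10]). For a torsion spin$^c$ structure $\mathfrak s$, the spectral sequence
$$\Lambda^*H^1(Y;\mathbb Z)[U^{\pm1}]\Rightarrow HF^\infty(Y,\mathfrak s)$$
has $d_3$ given by $\mu_Y$ and no later differentials. Thus $E^\infty=HC^\infty_*(Y)$.

Kronheimer and Mrowka [KM] proved the monopole analogue over $\mathbb Q$. Lin and Miller Eismeier [LM] computed the integral groups by a more complicated complex. Faulkner Valiente and Miller Eismeier [FM] showed that $HF^\infty$ and $HC^\infty$ are not *naturally* isomorphic, which is compatible with the conjecture.

Write $f(Y,\mathfrak s)$ and $c(Y)$ for the ranks over $\mathbb F_p[U^{\pm1}]$ of $HF^\infty(Y,\mathfrak s;\mathbb F_p)$ and $HC^\infty(Y;\mathbb F_p)$. Each equals the total dimension in two adjacent degrees.

**Theorem B.** For every prime $p$ there is a closed oriented 3-manifold $Y$ with $b_1(Y)=8p-2$ such that, for every torsion $\mathfrak s$,
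$$f(Y,\mathfrak s)\le c(Y)-4.$$
In particular, the graded groups $HF^\infty(Y,\mathfrak s;\mathbb Z)$ and $HC^\infty(Y;\mathbb Z)$ are not isomorphic. Conjecture 2 is false over $\mathbb Z$ for the connected sum $\#^nY$ for all large $n$.

### Conflicts with earlier claims

Theorem A(2) contradicts the solvable case of Conjecture 1, which is stated as a theorem in the preprint [GGG]. The case $p=2$ of Theorem B contradicts Theorem 1.1 of the preprint [Li]. I have not located the faulty steps in those arguments. The odd primes in Theorem B already disprove Conjecture 2 and do not conflict with [Li].

### The idea

Mark isolates the complex defined by a cubic tensor on an exterior algebra. He shows that its rank is multiplicative under sums. For $\Sigma_g\times S^1$ he reduces it to the cone of a Lefschetz operator $E$, whose extra kernel in characteristic $p$ produces torsion.

The Chevalley–Eilenberg complex of $L$ is built from the same operator, whereas the group involves $\exp(zE)$. When $z$ ranges over $\mathbb F_{p^2}$, the terms $zE$ and $z^pE^p/p!$ impose independent conditions. The second condition removes part of the extra kernel.

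Related ideas occur elsewhere. The exponential appears for $\Sigma_g\times S^1$ in [JM, FM]. Separating Frobenius twists by enlarging the field goes back to [CPSK], and Petrov [P] uses quadratic rings for a similar purpose. The difference between group and Lie tensor products is studied in [CI].

## 2. The algebraic computation

Put $F=O/pO\cong\mathbb F_{p^2}$. For commuting endomorphisms $\varphi,\psi$ of a vector space $M$, let $K(\varphi,\psi)$ be the Koszul complex
$$M\xrightarrow{\ (\varphi,\psi)\ }M^2\xrightarrow{\ (-\psi,\ \varphi)\ }M$$
in degrees $0,1,2$.

An *$\varepsilon$-module* is a finite-dimensional graded $F$-vector space $M$ with commuting square-zero operators $\varepsilon_{s,j}$, for $s=1,2$ and $1\le j\le g$, all homogeneous of the same positive degree. For $z\in F$ put

$$
X(z)=\sum_j\bigl(z\,\varepsilon_{1,j}+z^p\varepsilon_{2,j}\bigr),\qquad
\rho(z)=\prod_j(1+z\,\varepsilon_{1,j})(1+z^p\varepsilon_{2,j}).
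$$

Then $X$ is additive, and $\rho$ is a representation of the group $(F,+)$. This group is generated by $1$ and $\theta$. Define

$$
\alpha^i(M)=\dim_F H^iK\bigl(X(1),X(\theta)\bigr),\qquad
\beta^i(M)=\dim_F H^iK\bigl(\rho(1)-1,\rho(\theta)-1\bigr).
$$

If $O\cong\mathbb Z^2$ acts on $M$ through $\rho$, then
$$\beta^i(M)=\dim H^i(O;M)=\dim H_{2-i}(O;M).$$

Let $B=F[t_1,\dots,t_g]/(t_1^2,\dots,t_g^2)$. Make it an $\varepsilon$-module by letting $\varepsilon_{1,j}$ multiply by $t_j$ and setting $\varepsilon_{2,j}=0$.

**Proposition 3.** Every $\varepsilon$-module satisfies $\beta^i(M)\le\alpha^i(M)$. If $B$ is a direct summand of $M$, up to regrading, then $\alpha^i(M)-\beta^i(M)$ is at least $1,2,1$ for $i=0,1,2$ respectively.

*Proof.* We have $\rho(z)-1=X(z)+(\text{terms of higher degree})$. So each differential $d$ of the second Koszul complex equals the corresponding differential $d_0$ of the first, plus terms of higher degree. The lowest homogeneous component of an element of $\ker d$ lies in $\ker d_0$. Hence $\dim\ker d\le\dim\ker d_0$ and $\operatorname{rank}d\ge\operatorname{rank}d_0$. This gives $\beta^i\le\alpha^i$.

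Both invariants are additive under direct sums, so it remains to treat $M=B$. Let $e_k\in B$ be the $k$th elementary symmetric polynomial. Then
$$e_ke_l=\binom{k+l}{k}e_{k+l},\qquad X(z)=z\,e_1,\qquad \rho(z)=\sum_{k=0}^{2p-1}z^ke_k .$$
Thus $\alpha^0(B)=\dim\operatorname{Ann}(e_1)$.

A vector $v$ is fixed by $\rho(1)$ and $\rho(\theta)$ exactly when $\sum_{k\ge1}z^ke_kv=0$ for all $z\in F$. This polynomial in $z$ has degree at most $2p-1<p^2=|F|$, so all its coefficients must vanish. Therefore
$$\beta^0(B)=\dim\operatorname{Ann}(e_1,\dots,e_{2p-1}).$$

The element $e_{p-1}$ lies in the first annihilator but not in the second, because
$$e_1e_{p-1}=p\,e_p=0,\qquad e_pe_{p-1}=\binom{2p-1}{p}e_{2p-1}=t_1\cdots t_g\ne0 .$$
The last equality is Lucas's theorem. Hence $\alpha^0(B)>\beta^0(B)$.

Finally, the coefficient of $t_1\cdots t_g$ in a product is a perfect pairing on $B$. So $\dim B/I=\dim\operatorname{Ann}I$ for every ideal $I$, and both complexes have $\dim H^2=\dim H^0$. Their Euler characteristics vanish, so $\dim H^1=2\dim H^0$. ∎

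**Example.** For $p=2$, the space $\operatorname{Ann}(e_1)$ has basis
$$t_1+t_2+t_3,\qquad t_1t_2+t_1t_3,\qquad t_1t_2+t_2t_3,\qquad t_1t_2t_3 .$$
Only the last three are killed by $e_2$. So $\alpha(B)=(4,8,4)$ and $\beta(B)=(3,6,3)$.

**Coordinates.** Let $\sigma_1$ be the identity of $O$ and $\sigma_2$ the conjugation. Modulo $p$, $\sigma_2$ is the map $z\mapsto z^p$. Put $N=O^g\oplus O^g$, with elements $(x,y)$. Define additive maps $N\to O$ by
$$x_{s,j}=\sigma_s(x_j),\qquad y_{s,j}=\sigma_s(y_j).$$
The maps $z\mapsto z$ and $z\mapsto z^p$ form an $F$-basis of $\operatorname{Hom}(O,F)$. So the reductions of the $x_{s,j},y_{s,j}$ form a basis of $\operatorname{Hom}(N,F)$, and

$$
\Lambda:=\Lambda^*_F\operatorname{Hom}(N,F)=\bigotimes_{s,j}\Lambda(x_{s,j},y_{s,j}).\tag{1}
$$

We will use two different $\varepsilon$-module structures on $\Lambda$.

## 3. Proof of Theorem A

### Part 1

We may compute dimensions with coefficients in $F$. We have $\Gamma=N\rtimes O$, where $z$ acts by $(x,y)\mapsto(x,y+zx)$. Likewise $L=N\rtimes O$ with $[z,(x,y)]=(0,zx)$.

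Let $\varepsilon_{s,j}$ be the derivation of $\Lambda$ that sends $y_{s,j}$ to $x_{s,j}$ and kills the other generators. On its own factor of (1) it kills $1$, $x_{s,j}$ and $x_{s,j}y_{s,j}$. These operators commute and square to zero. So each exterior power $\Lambda^m$ is an $\varepsilon$-module, graded by the number of $x$'s.

Pullback by $z\in O$ fixes $x_{s,j}$ and sends $y_{s,j}$ to $y_{s,j}+\sigma_s(z)x_{s,j}$. It therefore acts on $H^*(N;F)=\Lambda$ as $\rho(z)$. The Lyndon–Hochschild–Serre spectral sequence gives

$$
\dim H^n(\Gamma;F)\le\sum_{i=0}^2\beta^i(\Lambda^{n-i}).\tag{2}
$$

In the Lie ring, $z$ acts on $\Lambda$ by the derivation $-X(z)$. Both $O$ and $N$ are abelian. So the Chevalley–Eilenberg complex of $L$ is, up to sign, the direct sum over $m$ of the complexes $K(X(1),X(\theta))$ on $\Lambda^m$, shifted by $m$. Hence

$$
\dim H^n(L;F)=\sum_{i=0}^2\alpha^i(\Lambda^{n-i}).\tag{3}
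$$

The operators $\varepsilon_{s,j}$ preserve the degree in each factor of (1). Consider the direct summand of $\Lambda^g$ that has degree one in every factor $(1,j)$ and degree zero in every factor $(2,j)$. It is isomorphic to $B$, with $1\in B$ corresponding to $y_{1,1}\cdots y_{1,g}$.

By Proposition 3, the right side of (2) is at most that of (3), and strictly less for $n=g,\,g+1,\,g+2$. ∎

### Part 2

Inequality (2) holds for the continuous cohomology of $\Gamma_p=(N\otimes\mathbb Z_p)\rtimes\mathbb Z_p^2$, with the same proof. Also $L$ and $L_p=L\otimes\mathbb Z_p$ have the same Chevalley–Eilenberg complex mod $p$. It remains to check saturability and identify the Lie algebra.

Recall from [La] that a *$p$-valuation* is a function $\omega$ on the group, infinite only at the identity, such that
$$\omega(a)>\tfrac1{p-1},\qquad \omega(ab^{-1})\ge\min\{\omega(a),\omega(b)\},$$
$$\omega([a,b])\ge\omega(a)+\omega(b),\qquad \omega(a^p)=\omega(a)+1.$$
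A complete $p$-valued group is *saturated* if every $a$ with $\omega(a)>p/(p-1)$ is a $p$th power. A pro-$p$ group of finite rank is *saturable* if it admits such a valuation.

For odd $p$, the exponential $u\mapsto1+u+u^2/2$ identifies $\Gamma_p$ with $L_p$ under the product $u*u'=u+u'+\frac12[u,u']$. The $p$th power of $u$ is $pu$, and the group commutator is the Lie bracket.

Let $v$ denote the least $p$-adic valuation of the entries of a vector. Put $\kappa=\frac{p}{2(p-1)}$ and define on $L_p$
$$\omega(z,x,y)=\min\{v(z)+\kappa,\ v(x)+\kappa,\ v(y)+2\kappa\}.$$
Since $\kappa>1/(p-1)$ and $[u,u']=(0,0,zx'-z'x)$, this is a $p$-valuation. If $\omega(u)>p/(p-1)=2\kappa$, then every coordinate of $u$ is divisible by $p$, so $u$ is a $p$th power. Thus $\Gamma_p$ is saturable.

Lazard's sum is $\lim p^{-n}(p^nu*p^nu')=u+u'$. His bracket is $\lim p^{-2n}[p^nu,p^nu']=[u,u']$. So the associated Lie algebra is $L_p$. ∎

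### Part 3

Put $O_p=O\otimes\mathbb Z_p$, and keep the block sizes $1,1,g$. For $i\ge1$, let $J_i\subset M_{2p+1}(O_p)$ consist of the matrices whose entries in block $(a,b)$ have valuation $v$ satisfying $3v+b-a\ge i$. Then $J_iJ_j\subset J_{i+j}$ and $pJ_i=J_{i+3}$.

The group $G=1+J_1$ is the pro-$p$ radical of a parahoric subgroup, and it contains $\Gamma_p$. For $p\ge5$ we have $1/3>1/(p-1)$. So the matrix exponential and logarithm are inverse bijections between $J_i$ and $1+J_i$. It follows that
$$\omega(1+u)=\max\{i/3:u\in J_i\}$$
is a saturated $p$-valuation on $G$, with Lie algebra $J_1$.

We use the following standard fact [La, So]. For a complete $p$-valued group $H$ of finite rank, put $\mathfrak h=\operatorname{gr}H/\pi\operatorname{gr}H$, where $\pi$ is induced by the $p$th power. Then $\operatorname{gr}\mathbb F_p[[H]]$ is the enveloping algebra of $\mathfrak h$. The resulting filtration on continuous cochains gives a convergent spectral sequence
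$$E_1=H^*(\mathfrak h;\mathbb F_p)\Rightarrow H^*(H;\mathbb F_p),$$
natural for inclusions that preserve the valuation.

For $G$ we have
$$\mathfrak h=\bigoplus_{i=1}^3J_i/J_{i+1}\cong J_1/pJ_1,$$
because the matrix units, multiplied by $1$ or $p$, form a homogeneous $F$-basis. For $\Gamma_p$ with the restricted valuation we have $\mathfrak h=L/pL$.

The inclusion $L/pL\to J_1/pJ_1$ has a Lie algebra retraction, given by reducing matrices mod $p$. So restriction from $G$ to $\Gamma_p$ is surjective on $E_1$.

If Conjecture 1 held for $G$, its spectral sequence would degenerate at $E_1$, by counting dimensions. By surjectivity and induction on the page, so would that of $\Gamma_p$. This contradicts Part 2. ∎

## 4. Proof of Theorem B

### Results used

Let $\mathfrak s$ be a torsion spin$^c$ structure on $Y$. Put $\mathbb T=H^1(Y;\mathbb R)/H^1(Y;\mathbb Z)$, and regard $\mu_Y$ as a class in $H^3(\mathbb T;\mathbb Z)$.

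**(a)** Every alternating integral 3-form on a lattice is isomorphic to $\mu_Y$ for some $Y$ [Su].

**(b)** $HF^\infty(Y,\mathfrak s;\mathbb Z)\cong\overline{HM}_*(Y,\mathfrak s;\mathbb Z)$ as relatively graded groups [KLT].

**(c)** For suitable triangulations there is a simplicial map $\zeta:\mathbb T\to S^3$ with the following properties. The pullback $\xi$ of a generating 3-cocycle represents $\pm\mu_Y$. The group $\overline{HM}_*(Y,\mathfrak s;\mathbb Z)$ is the homology of
$$\bigl(C_*(\mathbb T)[T^{\pm1}],\ \partial+T\,\xi\cap{}\bigr),\qquad \deg T=2.$$
See [KM, §§34–35.1] and also [LM].

**(d)** The complex $CF^\infty$ of a connected sum is the tensor product over $\mathbb Z[U^{\pm1}]$, up to quasi-isomorphism [OS2, §6]. The same holds for the cup complex [M, §3.2]. So $f$ and $c$ are multiplicative under connected sum.

We restate (c) topologically. Let $P\to\mathbb T$ be the pullback along $\zeta$ of the Moore path fibration of $S^3$. The monoid $\Omega S^3$ acts on $P$, and $H_*(\Omega S^3)=\mathbb Z[T]$. Before $T$ is inverted, the complex in (c) is Brown's twisted tensor product for this fibration [Br]. Therefore

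$$
HF^\infty(Y,\mathfrak s)\cong H_*(P)[T^{-1}]\tag{4}
$$

as relatively graded groups. By universal coefficients, (4) also holds with $\mathbb F_p$ coefficients.

### The manifold and its cup homology

For $z\in O$, define an alternating 2-form on $N$ by
$$q(z)=\sum_{s,j}\sigma_s(z)\,x_{s,j}\wedge y_{s,j}.$$
It is a trace from $O$, so it is integer-valued.

Let $a,a'$ be the basis of $\operatorname{Hom}(O,\mathbb Z)$ dual to $1,\theta$. By (a), choose $Y$ with $H^1(Y;\mathbb Z)=O\oplus N$ and
$$\mu_Y=a\wedge q(1)+a'\wedge q(\theta).$$
This is the trace from $O$ of the cup form $\sum_j z\wedge x_j\wedge y_j$ of $\Sigma_g\times S^1$. We have $b_1(Y)=2+4g=8p-2$.

Now let $\varepsilon_{s,j}$ act on $\Lambda$ as *multiplication* by $x_{s,j}y_{s,j}$, and grade $\Lambda$ by exterior degree. Multiplication by $q(z)$ reduces mod $p$ to $X(z)$. In characteristic zero,
$$\exp q(z)=\prod_{s,j}\bigl(1+\sigma_s(z)\,x_{s,j}y_{s,j}\bigr).$$
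So $\exp q(z)$ is integral, and multiplication by it reduces mod $p$ to $\rho(z)$.

Under its operator $\varepsilon$, each factor of (1) splits as $\langle1,xy\rangle\oplus\langle x\rangle\oplus\langle y\rangle$. Choose $\langle1,xy\rangle$ in every factor $(1,j)$ and $\langle x\rangle$ in every factor $(2,j)$. This gives a direct summand of $\Lambda$ isomorphic to $B$.

Set $U=1$ in the cup complex over $F$ and dualize. The result is $\Lambda(a,a')\otimes\Lambda$ with differential $\mu_Y\wedge$, which is $K(X(1),X(\theta))$. Proposition 3 gives

$$
c(Y)=\sum_i\alpha^i(\Lambda)\ \ge\ 4+\sum_i\beta^i(\Lambda).\tag{5}
$$

### The monodromy

Write $\mathbb T=\mathbb T_O\times\mathbb T_N$ according to the splitting $O\oplus N$. The composite $P\to\mathbb T\to\mathbb T_O$ is a fibration over a 2-torus. Its fibre $P_0$ is the restriction of $P$ to $\mathbb T_N$.

The ring $R=H^*(\mathbb T_N;\mathbb Z)[T]$ acts on $H_*(P_0;\mathbb Z)$, by cap products and the action of $\Omega S^3$.

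**Lemma 4.** $H_*(P_0;\mathbb Z)$ is a free $R$-module of rank one. The monodromy of $z\in O=\pi_1\mathbb T_O$ is multiplication by $\exp(\pm q(z)T)$, with a sign depending only on conventions.

*Proof.* Let $P'\to\mathbb T$ be the principal $K(\mathbb Z,2)$-fibration classified by the composite $\mathbb T\to S^3\to K(\mathbb Z,3)$. Let $P_0'$ be its restriction to $\mathbb T_N$.

The map $\Omega S^3\to K(\mathbb Z,2)$ is a rational equivalence. So $P_0\to P'_0$ induces an isomorphism on rational homology. This isomorphism is $R$-linear and commutes with monodromy.

Since $\mu_Y$ vanishes on $\mathbb T_N$, we have $P_0'\simeq\mathbb T_N\times K(\mathbb Z,2)$. The pullback of $\mu_Y$ to $S^1\times\mathbb T_N$ along the loop $z$ is the product of the generator of $H^1(S^1)$ with $q(z)$. The corresponding principal fibration is the mapping torus of
$$(w,\ell)\mapsto(w,\ \phi(w)\cdot\ell),$$
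where $\phi:\mathbb T_N\to K(\mathbb Z,2)$ represents $\pm q(z)$.

In $H_*(K(\mathbb Z,2);\mathbb Q)=\mathbb Q[T]$, the class $T^k/k!$ is dual to the $k$th power of the generator of $H^2$. So on rational homology the displayed map is
$$\gamma\otimes T^m\longmapsto\sum_k\bigl((\pm q(z))^k\cap\gamma\bigr)\otimes \frac{T^{k+m}}{k!}.$$
This proves the monodromy formula over $\mathbb Q$.

The integral Serre spectral sequence of $P_0\to\mathbb T_N$ has $E^2=H_*(\mathbb T_N)\otimes\mathbb Z[T]$. It degenerates rationally, by the comparison with $P_0'$. Since $E^2$ is torsion-free, induction on the page shows that it degenerates integrally.

Choose $u\in H_*(P_0;\mathbb Z)$ projecting to the fundamental class of $\mathbb T_N$. By Poincaré duality, the map $R\to H_*(P_0;\mathbb Z)$, $r\mapsto ru$, is an isomorphism on associated graded groups. Hence it is an isomorphism. In particular $H_*(P_0;\mathbb Z)$ is torsion-free, so the monodromy formula holds integrally. ∎

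Now take the Serre spectral sequence of $P\to\mathbb T_O$ with coefficients in $F$, and invert $T$. By Lemma 4 its second page is $H_*(O;\Lambda[T^{\pm1}])$, with $z$ acting by $\exp(\pm q(z)T)$. The sign is removed by the automorphism $z\mapsto-z$.

Graded $F[T^{\pm1}]$-modules are free, so ranks may be computed by setting $T=1$. The action then becomes $\rho$. By (4) and (5),
$$f(Y,\mathfrak s)\le\sum_i\beta^i(\Lambda)\le c(Y)-4 .$$
By universal coefficients, the integral groups are not isomorphic.

### Failure of Conjecture 2 over $\mathbb Z$

A difference between the integral groups could come from extensions rather than differentials. Multiplicativity rules this out.

For a finitely generated abelian group $A$, put $d(A)=\dim A/pA$. This is the minimal number of generators of $A\otimes\mathbb Z_{(p)}$, so it does not increase on passing to a subquotient.

Suppose $A$ is the sum of two adjacent homology groups of a 2-periodic complex of free abelian groups. The mod $p$ homology in those degrees has total dimension $d(A)+\dim A[p]$. This lies between $d(A)$ and $2d(A)$.

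Suppose Conjecture 2 holds for $(Z,\mathfrak t)$. Let $A_F$ and $A_C$ be the sums of two adjacent integral Floer and cup homology groups of $Z$. Then $A_F$ has a filtration with $b_1(Z)+1$ successive quotients, one for each exterior degree, whose direct sum is $A_C$. Therefore
$$c(Z)\le2d(A_C)\le2\bigl(b_1(Z)+1\bigr)d(A_F)\le2\bigl(b_1(Z)+1\bigr)f(Z,\mathfrak t).$$

For $Z=\#^nY$ and $\mathfrak t=\#^n\mathfrak s$, fact (d) turns this into
$$c(Y)^n\le2\bigl(n(8p-2)+1\bigr)\,f(Y,\mathfrak s)^n .$$
Since $c(Y)>f(Y,\mathfrak s)$, this fails for all large $n$. ∎
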